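# Embedded stable minimal hypersurfaces with arbitrarily fast area growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** In all sufficiently high dimensions we construct properly embedded stable minimal hypersurfaces of $\mathbb R^{n+1}$, diffeomorphic to $\mathbb R^n$, whose area grows faster than any prescribed function. For every $n\ge7$ we also construct a complete embedded stable minimal hypersurface, diffeomorphic to $\mathbb R^n$ and of bounded curvature, that is not proper.

## 1. Introduction

A two-sided minimal hypersurface $\Sigma^n\subset\mathbb R^{n+1}$ is *stable* if $\int|A|^2f^2\le\int|\nabla f|^2$ for all $f\in C_c^\infty(\Sigma)$. We answer two questions.

**The area growth problem.** *Does every complete, connected, embedded, stable minimal hypersurface satisfy $\mathcal H^n(\Sigma\cap B_R)\le CR^n$? Is this true at least when $\Sigma$ is properly embedded?*

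Such a bound is the standing hypothesis of the Schoen–Simon compactness theory [SS]. It holds for area-minimizing boundaries, and its analogue for stable nonlocal minimal surfaces holds in every dimension [CSV].

For $n\le6$ the answer is yes, because $\Sigma$ is flat. This is due to do Carmo–Peng, Fischer-Colbrie–Schoen [FS] and Pogorelov for $n=2$, and to Chodosh–Li [CL], Chodosh–Li–Minter–Stryker [CLMS], Mazet [M] and Hong–Li–Wang [HLW] for $n=3,4,5,6$ respectively. In all dimensions, Colding–Minicozzi [CM2] proved the bound for proper minimal submanifolds of sublinear height growth.

Embeddedness matters: some Hardt–Simon hypersurfaces [HS2] are diffeomorphic to $S^1\times\mathbb R^{n-1}$, and one can pass to the universal cover. Proper two-dimensional minimal surfaces with rapid area growth are known [RG], but these cannot be stable hypersurfaces. To my knowledge the problem was open for every $n\ge7$.

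**The embedded Calabi–Yau problem with bounded geometry.** *Is a complete embedded minimal hypersurface with bounded curvature and finite topology proper?*

In $\mathbb R^3$ either hypothesis suffices, by Rosenberg [R] and Colding–Minicozzi [CM1]. In $\mathbb R^4$ the answer is yes, by Aryan–McWeeney–Tinaglia [AMT]. Aryan–McWeeney [AM] constructed non-proper complete embedded examples for all $n\ge3$, but these have unbounded curvature and infinite topology.

Both questions have negative answers.

**Theorem A.** *There is $n_0$ with the following property. For every $n\ge n_0$ and every nondecreasing $F:(0,\infty)\to\mathbb R$, there is a smooth, properly embedded, stable minimal hypersurface $\Sigma\subset\mathbb R^{n+1}$, diffeomorphic to $\mathbb R^n$, such that*
$$\mathcal H^n(\Sigma\cap B_R)\ge F(R)\quad\text{for all large }R.$$

**Theorem B.** *For every $n\ge7$ there is a smooth, complete, embedded, stable minimal hypersurface in $\mathbb R^{n+1}$, diffeomorphic to $\mathbb R^n$ and with bounded second fundamental form, that has infinite area in some ball. In particular it is not proper.*

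The range $n\ge 7$ in Theorem B is optimal, by the flatness results above. We do not compute $n_0$.

**Method.** As background, recall the principle behind the maximum principle at infinity and the tubular neighborhood theorem of Espinar–Rosenberg [ER], which build on work of Mazet and Meeks–Rosenberg. A minimal sheet close to a minimal hypersurface produces a positive superharmonic function, so parabolicity prevents sheets from accumulating. Conversely, in [ER, §6], graphs of harmonic functions and barriers are used to produce new minimal sheets.

Our construction resembles this converse, in a non-parabolic setting. The universal cover of the minimal cone over $S^1\times S^{n-2}$ carries positive Jacobi fields $e^{\pm a\theta}r^{1-\kappa}$, where $\theta$ is the angle on $S^1$. Combinations that are monotone in $\theta$ have embedded spirals as their graphs, and we turn them into minimal hypersurfaces using barriers.

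Barriers near cones go back to [BDG]. The superposition of exponentials is modelled on [HN]. For large $n$ our equation approaches curve shortening flow, and the spirals of [Ha] guided the construction.

## 2. Preliminaries

We use the following standard facts (see [FS]).

- A positive function $v$ with $\Delta v+|A|^2v\le0$ implies stability.
- Normal components of Killing fields and of the position vector solve $\Delta v+|A|^2v=0$.
- Complete two-sided stable minimal surfaces in $\mathbb R^3$ are planes.

Both constructions solve an equation
$$W\operatorname{div}(\nabla u/W)-\langle\nabla h,\nabla u\rangle-c=0,\qquad W=\sqrt{1+|\nabla u|^2},\tag{1}$$
on a Riemannian manifold, with $h$ smooth and $c$ constant. A *subsolution* is a continuous function for which the left side is $\ge0$ in the viscosity sense.

**Lemma 1.** *Let $u^-\le u^+$, where $u^-$ is a subsolution and $u^+$ is a $C^2$ supersolution. Then the supremum of all subsolutions $\le u^+$ is a smooth solution between $u^-$ and $u^+$.*

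*Proof.* The equation is invariant under adding constants. So the strong maximum principle and the comparison principle hold between subsolutions and $C^2$ supersolutions. On small geodesic balls the Dirichlet problem is solvable for continuous data, and bounded solutions satisfy interior gradient estimates [CHH, Theorem 1.2 and §2.3]. Higher interior estimates follow. These are the ingredients of Perron's argument [GT, §2.8], which applies unchanged. ∎

## 3. Proof of Theorem B

Taking products with Euclidean space, it suffices to treat $n=7$.

Write points of $S^7\subset\mathbb C\times\mathbb R^6$ as $(e^{i\theta}\sin\alpha,\ \xi\cos\alpha)$ with $\xi\in S^5$. Put
$$\tan\alpha_0=1/\sqrt5,\qquad d=\alpha-\alpha_0,\qquad d_*=\pi/2-\alpha_0.$$
Let $\Omega\cong\mathbb R\times B^6$ be the universal cover of $\{d>0\}\subset S^7$, so that $\theta\in\mathbb R$.

The radial graph $r=e^\psi$ over $\Omega$ is minimal exactly when
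$$E[\psi]:=W\operatorname{div}(\nabla\psi/W)-7=0 .$$
Indeed $E=-rW\operatorname{div}N$ for the outward normal $N$. For $\psi=\psi(\alpha,\theta)$,
$$E=\frac1{W^2}\Big(\psi_{\alpha\alpha}+\frac{\psi_{\theta\theta}+\psi_\theta^2\psi_{\alpha\alpha}-2\psi_\alpha\psi_\theta\psi_{\alpha\theta}+\psi_\alpha^2\psi_{\theta\theta}+\psi_\alpha\psi_\theta^2\cot\alpha}{\sin^2\alpha}\Big)-(5\tan\alpha-\cot\alpha)\psi_\alpha-7.\tag{2}$$
Note that $\sin^2\alpha_0=1/6$ and $5\tan\alpha-\cot\alpha=12d+O(d^2)$.

For small $a\ge0$, let $\kappa\in[3,3.05]$ solve
$$\kappa^2-7\kappa+12+6a^2=0.\tag{3}$$

### The upper barrier

Let $g=\sin^3\alpha-5^{-3/2}\cos^3\alpha$. This function is $C^2$ on $\Omega$ and comparable to $d$. Define $\psi=\psi^+$ by
$$g(\alpha)=e^{-3\psi}+e^{a\theta-\kappa\psi}.$$
We claim that $E[\psi^+]\le0$ for small $a$.

Set $\lambda=e^{a\theta-\kappa\psi}/g\in(0,1)$ and $\beta=3+(\kappa-3)\lambda$. Differentiation gives
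$$\beta\psi_\alpha=-g'/g,\qquad\beta\psi_\theta=a\lambda,\qquad\beta\psi_{ij}=-(\log g)_{ij}+\lambda(1-\lambda)\omega_i\omega_j,$$
where $\omega_\alpha=-(\kappa-3)\psi_\alpha$ and $\omega_\theta=a-(\kappa-3)\psi_\theta$.

Substitute these in (2), and multiply the numerator and denominator of the first term by $d^2$. Since $g'\tan\alpha$ is smooth at $\pi/2$, we obtain $E[\psi^+]=\mathcal E(d,\lambda,a)$, where $\mathcal E$ is smooth for $d\in[0,d_*]$, $\lambda\in[0,1]$ and small $a\geq 0$. At $d=0$,
$$\beta\mathcal E=\beta^2+\lambda(1-\lambda)(\kappa-3)^2+6a^2\lambda+12-7\beta=\lambda(\kappa^2-7\kappa+12+6a^2)=0.$$
Thus $\mathcal E/d$ is continuous up to $d=0$. By compactness it suffices to show $\mathcal E\le-cd$, with $c>0$, when $a=0$.

For $a=0$, $\mathcal E$ is independent of $\lambda$. The graph is a dilate of $\{\rho^3-\sigma^3=1\}$, where $\rho=r\sin\alpha$ and $\sigma=r\cos\alpha/\sqrt5$. Regard $\rho$ as a function of $\sigma$ and put $t=\sigma/\rho$. Then
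$$-\sqrt{1+\rho_\sigma^2/5}\;\operatorname{div}N=\frac{\rho_{\sigma\sigma}}{5+\rho_\sigma^2}+\frac{\rho_\sigma}\sigma-\frac1\rho=-\frac{(1-t)^2(5+3t+t^2-t^3)}{\rho\,(5+t^4)}.$$
Since $\rho_\sigma=t^2\le1$, $1-t\ge cd$ and $W\ge c/d$, this gives $\mathcal E\le-cd$. The claim follows. Fix such a small $a>0$.

### The lower barrier

Let $(\kappa',a')$ be either $(3,0)$ or $(\kappa,a)$. For $L\ge1$ consider
$$\psi=(a'\theta-\log d)/\kappa'-Ld^{1/6}.$$
With $\tau=\kappa'Ld^{1/6}/6$ we have
$$-\psi_\alpha=\frac{1+\tau}{\kappa'd},\qquad\psi_{\alpha\alpha}=\frac{1+5\tau/6}{\kappa'd^2}.$$
For small $d$, (2) and (3) give, with $C$ independent of $L$,
$$E\ge\Big(7-\frac{12}{\kappa'}\Big)\frac{1+5\tau/6}{(1+\tau)^2}+\frac{12}{\kappa'}(1+\tau)-7-Cd(1+\tau)\ \ge\ \frac\tau3-Cd(1+\tau).$$
Here we used $(1+5\tau/6)(1+\tau)^{-2}\ge1-7\tau/6$ and $26/\kappa'-49/6\ge1/3$. Since $\tau\ge d^{1/6}/2$, we get $E\ge0$ for $d\le d_1$, where $d_1$ is independent of $L$.

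For $d_1\le d<d_*$, (2) gives $E\ge cL-C$, which is positive for large $L$. At $d=d_*$ the function $\psi$ has a conical minimum in the $B^6$ directions, so no $C^2$ function touches it from above. Thus $\psi$ is a subsolution.

The maximum of these two subsolutions differs from $\psi^+$ by a bounded function. Subtracting a constant gives a subsolution $\psi^-\le\psi^+$.

### The hypersurface

Lemma 1 gives a smooth solution $\psi$ on $\Omega$ with
$$\psi=\max\Big\{-\tfrac13\log d,\ \tfrac1\kappa(a\theta-\log d)\Big\}+O(1).\tag{4}$$
Let $\Sigma\cong\mathbb R^7$ be its radial graph in $\mathbb R^8$. It is stable, since the position vector has positive normal component.

*Embeddedness.* The barrier $\psi^+$ increases in $\theta$. Hence, for $t>0$, the function $\psi(\theta-t,\cdot)$ is a subsolution below $\psi^+$. Maximality gives $\psi_\theta\ge0$, and (4) and the strong maximum principle give $\psi_\theta>0$. The sheets over a small ball of $S^7$ are therefore strictly ordered by $\mathbb Z$. So $\Sigma$ is embedded.

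*Completeness.* By (4), $r$ and $r\sin\alpha$ have positive lower bounds on $\Sigma$. Along a path of finite length, both $r$ and $\theta$ are therefore bounded. By (4), $d$ is then bounded away from zero. So the path stays in a compact subset of $\Omega$.

*Infinite area.* On $\{\theta\le0,\ d\ge d_*/2\}$, which has infinite volume, $\psi$ is bounded. Its graph lies in a ball and has infinite area.

*Bounded curvature.* On $\{d\ge d_*/2\}$, (4) and interior estimates give $|A|\le C/r\le C$. Elsewhere $s:=r\cos\alpha$ has a positive lower bound, so it suffices to bound $s|A|$.

Suppose $s|A|$ is unbounded. Point-picking in intrinsic balls of radius $s/2$ yields rescalings that converge to a complete, nonflat, two-sided stable minimal hypersurface. Their distances to $\{s=0\}$ tend to infinity. By maximality $\psi$ is $O(6)$-invariant, so the limit is a product $S\times\mathbb R^5$. Then $S\subset\mathbb R^3$ is stable and nonflat, which is impossible. This proves Theorem B. ∎

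## 4. Angular graphs

We turn to Theorem A. Let $m=n-1$. Use coordinates $(w,z)=(\rho e^{i\theta},z)$ on $\mathbb C\times\mathbb R^m$, and put
$$s=|z|,\qquad\varepsilon=\frac1{m-1},\qquad\sigma=\sqrt\varepsilon\,s.$$
For a function $\varphi$ on $\Pi=\{(\rho,z):\rho>0\}$, the hypersurface
$$\Gamma=\{(\rho e^{i\varphi(\rho,z)},z)\}$$
is embedded. Its area element is $W\,d\rho\,dz$, where now $W=\sqrt{1+\rho^2|\nabla\varphi|^2}$. Its unit normal is $N=(e_\theta-\rho\nabla\varphi)/W$. It is minimal exactly when
$$\operatorname{div}X=0,\qquad X=\rho^2\nabla\varphi/W.\tag{5}$$
This is (1) for the metric $\rho^{-2}(d\rho^2+dz^2)$, with $h=-n\log\rho$ and $c=0$. Note that $|X|\le\rho$.

**Lemma 2.** *Suppose $\varphi$ solves (5) and is bounded on bounded subsets of $\Pi$. Let $\Sigma_\varphi$ be the union of $\Gamma$, the axis $\{w=0\}$, and the image of $\Gamma$ under $w\mapsto-w$. Then $\Sigma_\varphi$ is a smooth properly embedded minimal hypersurface diffeomorphic to $\mathbb R^n$. Moreover, $\varphi$ and $W$ extend continuously to $\rho=0$, with $W=1$ there.*

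*Proof.* We have $W\le1+X\cdot\nabla\varphi=1+\operatorname{div}(\varphi X)$. By the divergence theorem, $\Gamma$ has finite area in bounded sets.

It follows that $\liminf_{\delta\to0}\delta\int_{|z|<R}W(\delta,z)\,dz=0$ for every $R$. This quantity bounds the area of the straight-line homotopy from $\Gamma\cap\{\rho=\delta,\ |z|<R\}$ to the axis. So the boundary of the current $[\![\Gamma]\!]$ is the axis, with multiplicity one.

The rotations of $\Gamma$ foliate the complement of the axis. Their unit normal field is bounded and divergence free there. As the axis has codimension two, the field is weakly divergence free on $\mathbb R^{n+1}$. The calibration argument, applied to its mollifications, shows that $[\![\Gamma]\!]$ is area minimizing.

We now use the boundary regularity theorem of Hardt–Simon [HS1]. Near a point of a smooth multiplicity-one boundary, the support of a minimizing current of codimension one is one of the following:

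- a $C^{1,\alpha}$ hypersurface with that boundary;
- a hypersurface without boundary, on which the multiplicity jumps by one across the boundary of the current.

Since $[\![\Gamma]\!]$ has multiplicity one, the first case holds.

After a rotation, $\overline\Gamma$ is thus locally a graph $w_2=u(w_1,z)$ over $\{w_1\ge0\}$, with $u(0,z)=0$. The odd extension of $u$ is a $C^1$ weak solution of the minimal surface equation, and hence is smooth. Its graph is $\Sigma_\varphi$.

Write $u=w_1v$ with $v$ smooth. Locally $\varphi=\text{const}+\arctan v$, which gives the assertions about $\varphi$ and $W$. The signed radius $\pm\rho=w_1\sqrt{1+v^2}$, together with $z$, gives global coordinates on $\Sigma_\varphi$. Finally, $\Sigma_\varphi$ is closed in $\mathbb R^{n+1}$, and its two open halves are disjoint. ∎

Theorem A will follow from two propositions. For $\sigma_0>0$ put
$$D(\sigma_0)=\{\rho^2+(\sigma-\sigma_0)^2\le\sigma_0^2/16\}.$$
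Call a solution as in Lemma 2 *$M$-admissible* if

- it depends only on $(\rho,s)$;
- $\varphi_s\le0$;
- its oscillation on every $D(\sigma_0)$ is at most $M$.

**Proposition 3.** *There are absolute constants $M\ge 1$ and $m_1$ such that, for every $m\ge m_1$ and every nondecreasing $F$, some $M$-admissible solution satisfies $\mathcal H^n(\Sigma_\varphi\cap B_R)\ge F(R)$ for all large $R$.*

**Proposition 4.** *For each $M\ge1$ there is $m_2(M)$ such that $\Sigma_\varphi$ is stable whenever $m\ge m_2(M)$ and $\varphi$ is $M$-admissible.*

## 5. Proof of Proposition 3

We first choose a small absolute constant $a\le1/10$, and then take $m\ge a^{-2}$ large. In this section the positive constants $c,C$, and those implicit in $O(\cdot)$, are absolute. The constant $C_a$ depends only on $a$.

### Step 1. The barriers

Put
$$x=\rho^2,\qquad y=\sigma^2,\qquad T=1+x+y,\qquad q=(x-y)/T\in(-1,1).$$
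For $0\le t\le a$, let $b(t)$ be the smaller root of
$$2b=t^2+\tfrac2m(1+b)(1+2b).$$
Then $0<b(0)\le2/m$ and $0\le b(t)-b(0)\le t^2$.

Take any sequence with $a_0=a$ and $0<a_{j+1}\le a_j/2$. All estimates below are uniform in this sequence. Write $b=b(0)$ and $b_j=b(a_j)-b$, and set
$$f_j=e^{-a_j\theta}T^{-b_j},\qquad G=\sum_{j\ge0}(f_j-1),\qquad K=10^4,\qquad P(\theta,T)=T^{-b}(G-3K).$$
The series converges locally uniformly with all derivatives. By the definition of $b(t)$, applied term by term,
$$2TP_T+P_{\theta\theta}+\tfrac2m\big(P-TP_T+2T^2P_{TT}\big)=0.\tag{6}$$

For either choice of sign, let
$$\gamma=\pm\tfrac3{10},\qquad U=T(q+\gamma q^2),\qquad k=\pm K(1+y)^{-1/2},\qquad\Phi^\pm=U+k+P.$$
We have
$$Q:=-\Phi^\pm_\theta=T^{-b}\sum a_jf_j>0,$$
and $G$ runs from $+\infty$ to $-\infty$ as $\theta$ increases. So $\{\Phi^\pm=0\}$ is a graph $\theta=\varphi^\pm(x,y)$, smooth for $x,y\ge0$. Since $\Phi^-<\Phi^+$, we have $\varphi^-<\varphi^+$.

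We record the derivatives of $U$ in $(x,y)$:
$$U_x=1+\gamma(2q-q^2),\qquad U_y=-1-\gamma(2q+q^2),$$
$$D^2U(v,v)=\frac{2\gamma}T\big(v_1-v_2-q(v_1+v_2)\big)^2.\tag{7}$$

### Step 2. Estimates on $\{\Phi^\pm=0\}$

Put $\delta_0=|q|+T^{-3/4}$. If $\theta\ge0$, then $f_j\le1$ for all $j$. If $\theta\le0$, then
$$\sum(1-f_j)_+\le\sum a_j^2\log T\le\log T.\tag{8}$$
In both cases $\sum a_jf_j\le a(|G|+2+\log T)$. On the zero set $P=-U-k$, so
$$|P|\le CT\delta_0,\qquad Q\le CaT\delta_0.\tag{9}$$
Differentiating the series, and using $b\le2a^2$ and $b_j\le aa_j$, gives
$$|P_{\theta\theta}|\le aQ,\qquad|P_T|+|TP_{TT}|+|P_{T\theta}|\le Ca\delta_0.\tag{10}$$
For small $a$, (7) and (10) imply
$$\tfrac1{20}\le\Phi^\pm_x\le2,\qquad\Phi^+_y<0.$$
In particular, $\varphi^+$ is decreasing in $s$.

Next we claim that
$$cT^{1+b}\le f_0\le CT^{1+b}\qquad\text{if }x\le T/4.\tag{11}$$
In this region $Tq\le1-T/2$, so $-U\ge T/3-2$. Also $T^b|k|\le2K$. Since $G=3K-T^b(U+k)$, we get
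$$\tfrac13T^{1+b}-2T^{1/2}+K\le G\le CT^{1+b}.$$
Let $Y=e^{-a\theta}=f_0T^{b_0}$. For $j\ge1$, concavity gives
$$f_j-1\le Y^{a_j/a}-1\le2(a_j/a)Y^{1/2}.$$
Hence $G\le f_0+2Y^{1/2}\le2f_0+T^{1/2}$. It follows that $f_0\ge1+T^{1+b}/12$. Thus $\theta\le0$, and (8) gives $f_0\le G+1+\log T$. This proves (11).

Consequently,
$$Q\ge caT\quad\text{and}\quad\Big|\varphi^\pm+\frac{1+b+b_0}a\log T\Big|\le\frac Ca\qquad\text{if }x\le T/4.\tag{12}$$

### Step 3. The mean curvature

Write $\Phi=\Phi^\pm$, regarded locally as a function on $\mathbb R^{n+1}$. Let $\nu=\nabla\Phi/|\nabla\Phi|$ and $Z=\rho|\nabla\Phi|$. In the frame $(e_\rho,e_\theta,e_s)$,
$$Z\nu=\big(2x\Phi_x,\ -Q,\ 2\sqrt{\varepsilon xy}\,\Phi_y\big).$$
By (12) and $\Phi_x\geq 1/20$, we have $Z\ge caT$ on the whole zero set.

The left side of (5) for $\varphi^\pm$ has the sign of
$$\mathcal M:=\Delta\Phi-\nabla^2\Phi(\nu,\nu).$$
The entries of $\nabla^2\Phi$ in our frame are
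$$\begin{aligned}
H_{\rho\rho}&=2\Phi_x+4x\Phi_{xx},& H_{\theta\theta}&=2\Phi_x+\Phi_{\theta\theta}/x,& H_{ss}&=\varepsilon(2\Phi_y+4y\Phi_{yy}),\\
H_{\rho\theta}&=2\Phi_{x\theta}-\Phi_\theta/x,& H_{\rho s}&=4\sqrt{\varepsilon xy}\,\Phi_{xy},& H_{\theta s}&=2\sqrt{\varepsilon y/x}\,\Phi_{y\theta}.
\end{aligned}$$
The remaining $m-1$ directions contribute $2\Phi_y$ to the trace. Expanding, with $v=(\Phi_y,-\Phi_x)$ and $D^2$ the Hessian in $(x,y)$, we find
$$\mathcal M=2(\Phi_x+\Phi_y)+4\nu_\theta^2(x\Phi_x)_x+\frac{4x\Phi_x^2\Phi_{\theta\theta}}{Z^2}-4\nu_\rho\nu_\theta\Phi_{x\theta}+\varepsilon\mathcal R,$$
where
$$\begin{aligned}\mathcal R={}&\frac4{Z^2}\Big[2x\Phi_x\Phi_y(x\Phi_x+y\Phi_y)+4x^2y\,D^2\Phi(v,v)+y\Phi_y^2\Phi_{\theta\theta}\Big]\\&+\nu_\theta^2(2\Phi_y+4y\Phi_{yy})-\frac{8y\Phi_y\nu_\theta\Phi_{y\theta}}Z.\end{aligned}$$

Put $\delta=\delta_0+|\nu_\theta|\le3$. By (7) and (10),
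$$\mathcal M=I^\pm+\mathcal L+O(a\delta^2),\tag{13}$$
where
$$I^\pm=\mp\Big(\tfrac65q^2+K(1+y)^{-3/2}\Big)+4\nu_\theta^2(xU_x)_x,\qquad\mathcal L=4P_T+\frac{4x\Phi_x^2P_{\theta\theta}}{Z^2}+\varepsilon\mathcal R.$$

**Claim 1: $I^-\ge c\delta^2$ and $I^+\le-c\delta^2$.**

We have
$$(xU_x)_x=U_x+\gamma(1+q-1/T)(1-q)^2 ,$$
and the last term has absolute value at most $0.36$. For the minus sign this gives $(xU_x)_x\ge0.3$, which proves the first inequality.

For the plus sign, $(xU_x)_x\le2$. There are three cases.

- If $q\le-0.98$, then $4(xU_x)_x\le0.6$, so $I^+\le-1/2$.
- If $T\le100$, then $K(1+y)^{-3/2}\ge10$, so $I^+\le-2$.
- Otherwise $x\ge T/200$. Then (9) gives $|\nu_\theta|\le Q/(2x\Phi_x)\le Ca\delta_0$, so $I^+\le-c\delta^2$ for small $a$.

**Claim 2: $|\mathcal L|\le(Ca+C_a\varepsilon)\delta^2$.**

Since $Z^2\ge4x\Phi_xQ$, (10) shows that the first two terms of $\mathcal L$ are $O(a)$. Since $Z\ge caT$, we have $|\mathcal R|\le C_a$. This proves the claim when $\delta$ exceeds any fixed small absolute constant.

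When $\delta$ is small, $x$ and $y$ both equal $\frac T2(1+O(\delta))$, and $|k|/T+|k'|+T|k''|=O(\delta^2)$. From (7), (9) and (10),
$$\Phi_x=1+O(\delta),\qquad\Phi_y=-1+O(\delta),\qquad Z^2=(1+\varepsilon)T^2(1+O(\delta)).$$
Using also $xU_x+yU_y=U+\gamma q^2$, $U=-P-k$ and $T\delta\ge 1$, we get
$$x\Phi_x+y\Phi_y=TP_T-P+O(T\delta^2),\qquad D^2\Phi(v,v)=4P_{TT}+O(\delta^2/T).$$
As $\varepsilon/(1+\varepsilon)=1/m$, it follows that
$$\varepsilon\mathcal R=\frac4{mT}\Big(P-TP_T+2T^2P_{TT}+\tfrac12P_{\theta\theta}\Big)+O(\varepsilon\delta^2),$$
$$\frac{4x\Phi_x^2P_{\theta\theta}}{Z^2}=\frac2T\Big(1-\frac1m\Big)P_{\theta\theta}+O(a\delta^2).$$
The terms of $\mathcal L$ that are linear in $P$ cancel by (6). This proves Claim 2.

Now fix $a$ small, and then $m$ large. By (13) and the two claims, $\varphi^-$ is a subsolution of (5) and $\varphi^+$ is a supersolution.

### Step 4. The solution

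Let $\varphi$ be given by Lemma 1. It is bounded on bounded sets, and it is $O(m)$-invariant by maximality.

On $D(\sigma_0)$ we have $x\le T/4$, and $T$ varies by a factor of at most $3$. By (12), the oscillation of $\varphi$ there is at most $M:=C/a$.

To prove monotonicity, fix $t>0$ and let $\varphi^*$ be the reflection of $\varphi$ in $\{z_1=t\}$. Consider the function equal to $\max(\varphi,\varphi^*)$ on $\{z_1\le t\}$ and to $\varphi$ elsewhere. It is a subsolution, because a test function touching it from above on $\{z_1=t\}$ also touches $\varphi$ from above. It lies below $\varphi^+$, because $\varphi^+$ decreases in $s$. Maximality gives $\varphi^*\le\varphi$ on $\{z_1\le t\}$, and hence $\varphi_s\le0$. So $\varphi$ is $M$-admissible.

Finally, let $J$ be a large integer and $|z|\le1$. At $\rho=J$ and $\theta=\varphi^-$ we have
$$-G\ge0.7(J^2-1)-4K\ge J+2.$$
By (8), $\theta>0$. Therefore $1-f_j\le\min\{1,\ a_j(\theta+\log T)\}$, and so
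$$-G\le J+1+a_J(\theta+\log T).$$
Thus $\varphi(J,z)\ge1/a_J-\log(J^2+2)$. Also $\varphi(1/2,z)\le C/a$ by (12). Since $W\ge\rho|\varphi_\rho|$,
$$\mathcal H^n(\Sigma_\varphi\cap B_{J+1})\ge\tfrac12|B_1^m|\Big(\frac1{a_J}-\log(J^2+2)-\frac Ca\Big).$$
Choose the $a_J$, $J\ge1$, so small that the right side exceeds $F(J+2)$. This proves Proposition 3. ∎

## 6. Proof of Proposition 4

Let $\varphi$ be $M$-admissible. We shall show that $s|A|$ is small compared with $m$, and deduce stability from a Hardy inequality. Two estimates, both uniform in $m$, are needed. The first uses Korevaar's method [K].

**Lemma 5.** *For each $\delta>0$ there is $\ell=\ell(\delta,M)>0$ such that $W\le1+\delta$ wherever $\rho\le\ell\sigma/4$.*

*Proof.* Scale so that $\sigma=4$ at the point in question. Put $\chi=\rho^2+(\sigma-4)^2$, and work on the compact set $\overline\Gamma\cap\{\chi\le1\}$, on which $\theta=\varphi$ has oscillation at most $M$. In this proof derivatives are intrinsic to $\Gamma$.

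Let $\mathcal Df=\rho^{-2}\operatorname{div}(\rho^2\nabla f)$. Minimality and symmetry give
$$\mathcal D\theta=0,\qquad\Delta\rho=\frac{1-W^{-2}}\rho,\qquad\Delta\sigma=\frac1\sigma.$$
Hence
$$\mathcal D\chi\le7+4\sqrt\chi/\rho\le11\sqrt\chi/\rho.$$
The function $\rho/W$ is a positive Jacobi field, so it is superharmonic. Suppose that $W\eta=\rho\eta/(\rho/W)$ has a positive interior maximum off the axis. Then $\Delta(\rho\eta)\le0$ there, that is,
$$\mathcal D\eta+\eta\,(1-W^{-2})/\rho^2\le0.\tag{14}$$

First take $\eta=e^{L\zeta}-1$, where
$$L=200M^2,\qquad\zeta=1-\chi+\frac{\theta-\max\theta}{2M}.$$
Then $\zeta\le 1$ everywhere, $\zeta\le0$ on $\{\chi=1\}$, and $\zeta\ge1/4$ on $\{\chi\le1/4\}$. At a maximum of $W\eta$ off the axis, (14) gives $L|\nabla\zeta|^2\le11/\rho$. If $W\ge16M$ at that point, then
$$|\nabla\zeta|\ge\langle\nabla\zeta,e_\theta\rangle\ge\frac{1-W^{-2}}{2M\rho}-\frac2W\ge\frac1{4M\rho},$$
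which is a contradiction since $\rho\le1$. On the axis $W=1$. So $W\le 16M$ at the maximum in all cases, and therefore $W\le W_0(M)$ on $\{\chi\le1/4\}$.

Next take $\eta=(\ell^2+\chi)^{-\beta}$ on $\{\chi\le1/4\}$, with $0<\beta<1/11$. Then $\mathcal D\eta\ge-11\beta\eta/\rho^2$. So at a maximum of $W\eta$, either $\chi=1/4$ or $1-W^{-2}\le11\beta$. On $\{\chi\le\ell^2\}$ this gives
$$W\le\max\big\{2^\beta(1-11\beta)^{-1/2},\ W_0(8\ell^2)^\beta\big\}.$$
Choose $\beta$ small, and then $\ell$ small. ∎

**Lemma 6.** *Every compact regular level arc $\gamma$ of $\varphi$ in the quadrant $\{\rho,s>0\}$ satisfies*
$$\int_\gamma\rho\,s^{m-1}\sqrt{1-N_\theta^2}\;dl\ \le\ \max_{\partial\gamma}\frac{\rho s^m}m.$$

*Proof.* Let $\Psi(\rho,s)=\int_0^st^{m-1}X_\rho(\rho,t)\,dt$, where $X_\rho,X_s$ denote the components of $X$. By (5),
$$\partial_s\Psi=s^{m-1}X_\rho,\qquad\partial_\rho\Psi=-s^{m-1}X_s\ge0.$$
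Since $|X|\le\rho$, we have $|\Psi|\le\rho s^m/m$. In particular $\Psi\to0$ as $\rho\to0$. Hence $0\le\Psi\le\rho s^m/m$.

Along $\gamma$ the field $X$ is normal and nonzero. So $\Psi$ is monotone on $\gamma$, with
$$|d\Psi/dl|=s^{m-1}|X|=\rho s^{m-1}\sqrt{1-N_\theta^2}.$$
Integrating proves the lemma. ∎

Let $S=\{(w,|z|):(w,z)\in\Sigma_\varphi,\ z\ne0\}\subset\mathbb R^3$ be the profile surface. It satisfies
$$\operatorname{div}_SN+(m-1)N_s/s=0,\qquad|A_{\Sigma_\varphi}|^2=|A_S|^2+(m-1)N_s^2/s^2.\tag{15}$$

**Lemma 7.** *If $m$ is large in terms of $M$, then $s|A_S|\le m/5$.*

*Proof.* Suppose not. Then there are $M$-admissible solutions with $m_i\to\infty$, and points $p_i\in S_i$ at which $s|A_{S_i}|>m_i/5$.

On the intrinsic ball about $p_i$ of radius $r_i=s(p_i)/\sqrt{m_i}$, let $q_i$ maximize $|A_{S_i}|\,(r_i-\operatorname{dist}(p_i,\cdot))$. Put $\Lambda_i=|A_{S_i}|(q_i)$ and $s_i=s(q_i)$. Along a subsequence,
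$$m_i/(s_i\Lambda_i)\to c\in[0,5].$$
The surfaces $\Lambda_i(S_i-q_i)$ have $|A|\le2$ on intrinsic balls of radius $\sqrt{m_i}/10$. By (15), they subconverge smoothly to a complete, connected, two-sided immersed surface $S_\infty$ with
$$|A|(0)=1,\qquad\operatorname{div}N+cN_s=0.$$
We cannot have $N_s\equiv0$, since $S_\infty$ would then be a minimal cylinder, hence a plane.

If $\Lambda_i\rho(q_i)$ were bounded along a subsequence, then $\rho/\sigma=O(m_i^{-1/2})$ on bounded rescaled regions. Lemma 5 would give $N_s\equiv0$. Therefore $\Lambda_i\rho(q_i)\to\infty$.

By symmetry we may assume that $q_i$ lies in the half of $S_i$ corresponding to $\Gamma$. After rotations, $e_\rho$ and $e_\theta$ converge to constant vectors, and $N_\theta\ge0$ and $N_s\ge0$ on $S_\infty$. The strong maximum principle gives $N_s>0$.

If $c=0$, then $S_\infty$ is minimal and stable, hence flat. So $c>0$, and $S_\infty$ is a complete mean convex translator of mean curvature flow in $\mathbb R^3$. By Spruck–Xiao [SX] it is convex, and so it is a complete graph. By Hoffman–Ilmanen–Martín–White [HIMW], a complete translating graph is a bowl, a $\Delta$-wing, or a possibly tilted grim reaper.

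The bowl and the $\Delta$-wings are strictly convex and have a lowest point, near which $N_\theta$ would change sign. So $S_\infty$ is a grim reaper over a strip. Its normal tends to opposite horizontal vectors at the two edges of the strip. Since $N_\theta\ge0$, the strip is parallel to $e_\theta$.

The plane $e_\theta^\perp$ therefore cuts $S_\infty$ transversally in a U-shaped curve. Along both ends of this curve the height $t$ tends to $+\infty$ and $N_\theta\to0$. Let $\gamma_h$ be its part with $t\le h$. By transversality, $\gamma_h$ is a $C^1$ limit of rescaled regular level arcs of $\varphi_i$.

Apply Lemma 6 to these arcs, and divide by $\rho(q_i)s_i^{m_i-1}/\Lambda_i$. In the limit,
$$\int_{\gamma_h}e^{ct}\sqrt{1-N_\theta^2}\;dl\le e^{ch}/c.$$
Because the curve has two ends, the left side is at least $(2-o(1))e^{ch}/c$ as $h\to\infty$. This is a contradiction. ∎

We can now finish. Put $p=(m-2)/2$. By (15) and Lemma 7, for large $m$,
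$$s^2|A_{\Sigma_\varphi}|^2\le m^2/25+m\le p^2.$$
On $\Sigma_\varphi\cap\{s>0\}$ we have $\Delta s=(m-1)/s$ and $|\nabla s|\le1$. Hence
$$\Delta s^{-p}\le-p(m-2-p)s^{-p-2}=-p^2s^{-p-2}\le-|A_{\Sigma_\varphi}|^2s^{-p}.$$
So the stability inequality holds for test functions supported in $\{s>0\}$. The set $\Sigma_\varphi\cap\{s=0\}$ is a smooth curve of codimension $m\geq 3$ in $\Sigma_\varphi$, and thus has zero capacity. The inequality therefore holds for all test functions. This proves Proposition 4. ∎

Lemma 2 and Propositions 3 and 4 prove Theorem A, with $n_0=1+\max\{m_1,m_2(M)\}$. ∎
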